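\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\To}{\longrightarrow}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\cat}{{}^\frown}
\newcommand{\PROOF}{\smallskip\noindent PROOF: }
\newcommand{\END}{\hfill$\square$\medskip}

\begin{document}

\title[Products of weak Asplund spaces]{Products of weak Asplund spaces and Hilbert spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove in ZFC that there is a compact space $K$ such that $C(K)$ is weak Asplund while its product with a suitable Hilbert space is not. Hence weak Asplund spaces are not stable under finite products, and they form a class strictly larger than Stegall's, with no additional set-theoretic assumption.
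\end{abstract}

\maketitle

A Banach space is \emph{weak Asplund} if every continuous convex function on an open convex subset of it is G\^ateaux differentiable on a residual set. The usual way to recognize such a space is the following chain of classes, each contained in the next \cite{Fabian}: Asplund generated spaces, their subspaces, spaces with weak$^*$ fragmentable dual ball, Stegall's class, and weak Asplund spaces. Recall that $X$ is in \emph{Stegall's class} if every minimal usco from a Baire space into $(X^*,w^*)$ is single-valued on a residual set.

The stability problems at the beginning of this chain are well understood. Avil\'es \cite{Aviles} showed that the bounding number $\bb$ is the least density character of a subspace of an Asplund generated space which is not Asplund generated. Avil\'es and Koszmider \cite{AK} settled the topological counterpart, by showing that Radon-Nikod\'ym compacta are not stable under continuous images.

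Much less is known at the other end. All the smaller classes are stable under finite products, and it is an old problem whether weak Asplund spaces are. It goes back to Larman and Phelps \cite{LP}, see also \cite{Fabian}. Even for $X\times\mathbb R$, a positive answer has appeared only in a recent preprint \cite{Shang}. A related problem is whether the last classes of the chain are different. Using compact spaces introduced by Kalenda \cite{Kalenda1}, Kenderov, Moors and Sciffer \cite{KMS} obtained, under an additional axiom, a weak Asplund space whose dual is not weak$^*$ fragmentable. Kalenda \cite{Kalenda2} obtained one outside Stegall's class, under assumptions equiconsistent with a measurable cardinal; see also \cite{KK}. Our main result answers both problems in ZFC.

\begin{thm}\label{main}
There are a zero-dimensional compact space $K$ of weight at most $\beth_{\omega_1}$ and a set $\Gamma$ such that $C(K)$ is weak Asplund, but neither $C(K)\times\ell_2(\Gamma)$ nor $C(K)\times c_0(\Gamma)$ is weak Asplund.
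\end{thm}

Stegall's class contains the Hilbert spaces and is stable under finite products \cite[Chapter 3]{Fabian}. Therefore:

\begin{cor}
The product of two weak Asplund spaces need not be weak Asplund. There is a weak Asplund space which is not in Stegall's class, and whose dual ball is therefore not weak$^*$ fragmentable.
\end{cor}

Like Kalenda's spaces, $K$ is obtained by splitting some points of a Radon-Nikod\'ym compact space in two. We arrange that the subgradients of a convex function on $C(K)$ generically give no mass to a splitting that matters, while a large Hilbert factor provides enough parameters to steer them to one. Sections \ref{split} and \ref{products} contain the two corresponding criteria.

The choice of the split points depends on a reflection principle (R). In section \ref{low} we build a space of weight $\omega_1$, in different ways for $\bb>\omega_1$ and for $\bb=\omega_1$. In section \ref{reflection} we show that it works if (R) holds. In sections \ref{high} and \ref{nonreflection} we build a space of weight $\beth_{\omega_1}$ which works if (R) fails. We do not decide whether closed subspaces of weak Asplund spaces are weak Asplund.

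Several ideas are borrowed. The case $\bb=\omega_1$ adapts Todor\v{c}evi\'c's construction of S-spaces from an unbounded chain \cite{Tod1}. Section \ref{reflection} uses the method of Foreman, Magidor and Shelah \cite{FMS} for catching antichains. Large cardinal arguments of this kind were brought to Stegall's class by Todor\v{c}evi\'c \cite{Tod2}. The rank argument in section \ref{high} is in the style of \cite{BD}. The second half of section \ref{nonreflection} is inspired by the proof by Sakai and Veli\v{c}kovi\'c \cite{SV} that semi-stationary reflection implies the singular cardinal hypothesis. For elementary submodels in Banach space theory, see \cite{Cuth}.

\medskip
We fix some notation. Put $\lambda_j=\beth_{1+j}$ for $j<\omega_1$, $\lambda=\beth_{\omega_1}$ and $\chi=(\beth_{\omega_1+\omega})^+$. As usual, $H_\kappa$ is the family of sets of hereditary cardinality less than $\kappa$. A \emph{model} is a countable elementary submodel of $(H_\chi,\in)$. For countable sets $a,b$ we write $\delta_a=a\cap\omega_1$, and $a\sqsubseteq b$ means that $a\subset b$ and $\delta_a=\delta_b$. An \emph{extension} of a model $N$ is a model $N'\sqsupseteq N$. We use the following standard facts \cite{Jech}, where $Y$ is uncountable.

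\begin{itemize}
\item If $T\subset[Y]^\omega$, $N$ is a model containing $T$ and $Y$, and $N\cap Y\in T$, then $T$ is stationary. Given $p\in H_\chi$, the sets $N\cap Y$, for models $N\ni p$, include all countable sets closed under a certain function $Y^{<\omega}\To Y$, so they meet every stationary set.
\item If $c\subset Y\in N$, then the set $N[c]$ of all values $F(u)$, with $F\in N$ a function and $u\in c^{<\omega}$, is an elementary submodel of $H_\chi$ containing $N\cup c$.
\end{itemize}

\section{Split compacta}\label{split}

Let $\Omega$ be a scattered compact space, $\Lambda$ its set of isolated points and $B=\Omega^\omega$. For $s\in\Lambda^{<\omega}$, the \emph{cylinder} $[s]$ is the clopen set of points of $B$ which extend $s$.

\begin{defn}
A \emph{splitting} consists of a set $A\subset\Lambda^\omega$ and sets $U_x\subset B$, $x\in A$, with the following property. For each $x\in A$ and each $y\in B\setminus\{x\}$, either $1_{U_x}$ is constant near $y$, or $y\in A$ and $U_x$ coincides with $U_y$ near $y$. Moreover, for each $x$ the first alternative holds for all but countably many $y$.
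\end{defn}

Given a splitting, let $\hat y=(y,(1_{U_x}(y))_{x\in A})$ for $y\in B$, and let $K$ be the closure of $\{\hat y:y\in B\}$ in $B\times\{0,1\}^A$. We denote by $\pi:K\To B$ and $e_x:K\To\{0,1\}$ the projections. By the definition, the fibre $\pi^{-1}(y)$ is $\{\hat y\}$ if $y\notin A$. If $y\in A$, it has at most two points, and $e_y$ separates them. Also, $e_x=1_{U_x}\circ\pi$ outside countably many fibres over points of $A$. All the objects that we consider belong to $H_\chi$.

A point $z\in C(K)$ is \emph{generic} over a model $N\ni K$ if it is in the closure of $N\cap C(K)$ and lies in no nowhere dense subset of $C(K)$ which belongs to $N$. It then lies in every residual set which belongs to $N$. By a \emph{base} we mean the family of open balls with rational radii and centres in some dense subset of $C(K)$.

\begin{lem}\label{generic}
\begin{enumerate}
\item For each $p\in H_\chi$, the points which are generic over some model containing $p$ form a residual set.
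\item Let $z$ be generic over $N$. Let $N$ contain a base $\BB$, a set $G\subset C(K)$ and a relatively closed subset $C$ of $G$ with $z\in C$. Then there is $V\in\BB\cap N$ with $z\in V$ and $V\cap G\subset C$.
\end{enumerate}
\end{lem}

\PROOF (1) In the Banach-Mazur game, the second player builds an increasing sequence of models containing $p$ and $K$, the $n$-th of which meets the $n$-th move of the opponent. He plays balls with nested closures and radii tending to $0$. By bookkeeping, each nowhere dense set in each of the models is avoided by one of his balls. The limit point is generic over the union of the models.

(2) The relative boundary of $C$ in $G$ is nowhere dense and belongs to $N$, so $z$ is in the relative interior of $C$. The members of $\BB\cap N$ contain a neighbourhood base at $z$.\END

Let $\varphi$ be a convex $1$-Lipschitz function on $C(K)$. Consider the weak$^*$ compact set of pairs $(\mu_1,\mu_2)$ of positive measures on $K$ of mass at most $1$. Choose a minimal usco $\tilde\Phi$ from $C(K)$ into this set such that $\mu_1-\mu_2\in\partial\varphi(z)$ for $(\mu_1,\mu_2)\in\tilde\Phi(z)$. Continuous images of minimal uscos are minimal uscos. So $\Phi(z)=\{\mu_1-\mu_2:(\mu_1,\mu_2)\in\tilde\Phi(z)\}$ defines a minimal usco contained in $\partial\varphi$.

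If $L$ is a scattered compact space, then $B\times L$ is Radon-Nikod\'ym compact \cite{Namioka}. Hence $C(B\times L)$ is Asplund generated, and so it is in Stegall's class \cite{Fabian}. In particular, there is a residual set $G_0\subset C(K)$ such that for $z\in G_0$ the measure $m_z=\pi_*(\mu_1+\mu_2)$ does not depend on $(\mu_1,\mu_2)\in\tilde\Phi(z)$. The map $z\mapsto m_z$ is weak$^*$ continuous on $G_0$, and $\pi_*|\mu|\le m_z$ for $\mu\in\Phi(z)$.

\begin{lem}\label{atom}
Let $N$ be a model containing the splitting, $\varphi$, $\tilde\Phi$ and $G_0$. Suppose that $z$ is generic over $N$ and $\varphi$ is not G\^ateaux differentiable at $z$. Then there is $x\in A$ such that:
\begin{enumerate}
\item[(a)] $|\mu|(\pi^{-1}(x))>0$ for some $\mu\in\Phi(z)$.
\item[(b)] $\pi^{-1}(x)$ has two points, and no continuous map $q\in N$ from $K$ onto a scattered compact space separates them. In particular, $x\notin N$.
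\item[(c)] All finite initial segments of $x$ belong to $N$.
\item[(d)] There are $G\subset C(K)$ and a continuous $\psi:G\To\Lambda^\omega$, both in $N$, with $z\in G$ and $\psi(z)=x$.
\end{enumerate}
\end{lem}

\PROOF If $\Phi(z)$ were a singleton, $\partial\varphi$ would have a selection which is norm-to-weak$^*$ continuous at $z$, and $\varphi$ would be differentiable at $z$ \cite{Phelps}. So there are $\mu\ne\nu$ in $\Phi(z)$. If $q\in N$ maps $K$ continuously onto a scattered compact space, then $(\pi,q)_*\circ\Phi$ is single-valued on a residual set belonging to $N$. Thus
\begin{equation}\label{push}
(\pi,q)_*(\mu-\nu)=0,\quad\text{and in particular }\pi_*(\mu-\nu)=0.
\end{equation}
Suppose that $\mu-\nu$ has no atom over a point of $A$. Then each $e_x$ agrees $|\mu-\nu|$-almost everywhere with the Borel function $1_{U_x}\circ\pi$. So $\mu-\nu$ vanishes on the algebra generated by $C(B)\circ\pi$ and the functions $e_x$. This algebra is dense, which is a contradiction. Hence there is an atom over some $x\in A$. Exchanging $\mu$ and $\nu$ if necessary, we get (a). By \eqref{push} we get (b), the last assertion by taking $q=e_x$.

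Let $s$ be an initial segment of $x$, so that $m_z[s]>0$. Since $z$ is in the closure of $N\cap G_0$, there is $z'\in N\cap G_0$ with $m_{z'}[s]>0$. The set of $t\in\Lambda^{<\omega}$ with $m_{z'}[t]>0$ is countable and belongs to $N$, so $s\in N$. This is (c).

Choose a rational $r$ and an initial segment $s$ of $x$ with $r<m_z(\{x\})\le m_z[s]<2r$. Let $G$ be the set of $z'\in G_0$ such that $m_{z'}[s]<2r$ and, for each $k\ge|s|$, some $t\in\Lambda^k$ extending $s$ has $m_{z'}[t]>r$. These $t$ are unique and form a branch $\psi(z')$. Since $m_{z'}[t]>r$ is an open condition, $\psi$ is continuous. This is (d).\END

Continuous convex functions agree locally with Lipschitz convex functions defined on the whole space, and locally residual sets are residual. So, by Lemma \ref{generic}(1), in order to prove that $C(K)$ is weak Asplund it is enough to derive a contradiction from the situation of Lemma \ref{atom}. In doing so we may assume that $N$ contains any parameters fixed in advance.

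\section{Products with Hilbert spaces}\label{products}

A \emph{tree} is a subset $\tau$ of $\Lambda^{<\omega}$ closed under initial segments, and $[\tau]\subset\Lambda^\omega$ is its set of branches. We say that $x\in A$ \emph{splits} $\tau$ if every neighbourhood of $x$ contains points of $[\tau]\setminus A$ both inside and outside $U_x$.

\begin{defn}
A \emph{system of trees} is an order preserving map $p\mapsto\tau_p$ from a partially ordered set $\PP$ without minimal elements to trees, such that:
\begin{enumerate}
\item each $\tau_p$ has a branch outside $A$;
\item for each $s\in\tau_p$ there is $q\le p$ such that all nodes of $\tau_q$ are comparable with $s$.
\end{enumerate}
In the \emph{game on $\PP$}, players I and II alternately choose the terms of a non-increasing sequence in $\PP$. The system is \emph{resistant} if for each strategy of II there are a play following it and a point $x\in A$ which splits $\tau_p$ for every move $p$ of that play.
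\end{defn}

\begin{prop}\label{product}
If there is a resistant system of trees, then there is a set $\Gamma$ such that $C(K)\times E$ is not weak Asplund for $E=\ell_2(\Gamma)$ and for $E=c_0(\Gamma)$.
\end{prop}

\PROOF Let $L_p$ be the closure of $\{\hat y:y\in[\tau_p]\setminus A\}$. If an open set $O$ meets $L_p$, it contains the whole fibre over some $y\in[\tau_p]\setminus A$, and hence $\pi^{-1}[y|n]$ for some $n$. So there is $q\le p$ with $L_q\subset O$. If $x$ splits $\tau_p$, then $L_p$ contains two points over $x$. It is therefore enough to show the following: if $C(K)\times E$ is weak Asplund, then II has a strategy for which the sets $L_p$ of each play have only one common point.

Let $\Gamma$ be the set of nonempty finite non-increasing sequences in $\PP$, and let $\mathbf e_s$, $s\in\Gamma$, be the unit vectors. For $s\in\Gamma$ with last term $p$, put $L_s=L_p$ and $v_s=\sum_{k=1}^{|s|}2^{-k}\mathbf e_{s|k}\in E^*$. Define
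$$\varphi_s(z,u)=\max_{L_s}z+\langle v_s,u\rangle,\qquad\varphi=\sup_{s\in\Gamma}\varphi_s.$$
The function $\varphi$ is convex and Lipschitz. Let $W_s$ be the open set where $\sup\{\varphi_t:t\not\supseteq s\}<\varphi$.

\smallskip
\emph{Claim.} Let $W\subset W_s$ be open and nonempty, and let $\varepsilon>0$. There are $(z,u)\in W$ and $t\supseteq s$ such that $z$ oscillates at most $\varepsilon$ on $L_t$, and $W$ meets $W_{t\cat q}$ whenever $t\cat q\in\Gamma$.

\smallskip
Take $(z,u)\in W$ with $u$ finitely supported, and $r>0$ such that the closed ball of radius $r$ around it is contained in $W$. Let $S\subset\Gamma$ be finite, closed under nonempty initial segments, and contain $s$ and the support of $u$. If $t\supseteq s$ and $t'$ is its longest initial segment in $S$, then $\varphi_t(z,u)\le\varphi_{t'}(z,u)$. So $\varphi(z,u)=\varphi_{t_0}(z,u)$ for some $t_0\in S$ extending $s$.

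Fix a positive $\eta<\min(\varepsilon,r2^{-|t_0|-2})$. There is $t=t_0\cat q_0\in\Gamma$ such that $z>\max_{L_{t_0}}z-\eta$ on $L_t$. As $\PP$ has no minimal elements, we may assume that $t\notin S$. For $t^*=t\cat q\in\Gamma$ we then have $\varphi_{t^*}(z,u)\ge\varphi(z,u)-\eta$. Adding $r\mathbf e_{t^*}$ to $u$ increases $\varphi_{t^*}$ by $r2^{-|t_0|-2}>\eta$, and does not change $\varphi_{t'}$ for $t'\not\supseteq t^*$. Hence $(z,u+r\mathbf e_{t^*})\in W\cap W_{t^*}$, and the claim is proved.

\smallskip
Suppose that $\varphi$ is G\^ateaux differentiable on the intersection of dense open sets $O_n$. At round $n$, player II has a sequence $s_n\in\Gamma$ ending with the last move of I, and a nonempty open set $W'_n\subset W_{s_n}$. At the start, $s_0$ consists of the first move of I and $W_0'=W_{s_0}$, which contains $(0,\mathbf e_{s_0})$. He takes an open ball $V_n$ of diameter less than $2^{-n}$ with closure in $W_n'\cap O_n$. He applies the claim to $V_n$ with $\varepsilon=2^{-n}$, and plays the last term of $t$. When I answers $q$, he puts $s_{n+1}=t\cat q$ and $W'_{n+1}=V_n\cap W_{s_{n+1}}$.

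Let $(z,u)$ be the common point of the balls $V_n$, let $v=\lim v_{s_n}$, and let $k\in\bigcap_nL_{s_n}$. The functional $(z',u')\mapsto z'(k)+\langle v,u'\rangle$ is dominated by $\varphi$. We have $\varphi(z,u)=\sup_{t\supseteq s_n}\varphi_t(z,u)$ for all $n$, and the oscillation of $z$ on $L_{s_n}$ tends to $0$. So this functional agrees with $\varphi$ at $(z,u)$, and it is a subgradient there. Since $\varphi$ is differentiable at $(z,u)$, there is only one such $k$.\END

\section{Split compacta of low weight}\label{low}

\begin{thm}\label{small}
There is a splitting $A=\{x_\alpha:\alpha\in I\}$, where $I\subset\omega_1$ contains all nonzero limit ordinals, such that $K$ has weight at most $\omega_1$, $C(K)$ is weak Asplund, and the following holds.
\begin{enumerate}
\item[$(\dagger)$] Let $N$ be a model containing the enumerated splitting, and let $\delta=\delta_N$. Then the finite initial segments of $x_\delta$ belong to $N$, and $x_\delta$ splits every tree $\tau\in N$ of which it is a branch.
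\end{enumerate}
\end{thm}

\noindent PROOF WHEN $\bb>\omega_1$: Let $\Omega=[0,\omega_1]$. For each nonzero limit $\alpha<\omega_1$, let $x_\alpha$ be a strictly increasing sequence of successor ordinals with supremum $\alpha$. Let $U_x$ be the set of points of $B$ lexicographically smaller than $x$. Then $1_{U_x}$ is locally constant off $x$, so we have a splitting.

To check $(\dagger)$, let $\tau'\in N$ be the tree of all $s$ such that $s\subset x_\alpha\in[\tau]$ for stationarily many $\alpha$. Then $x_\delta\in[\tau']$. The same holds for any other model containing $\tau$ and the splitting, so each node of $\tau'$ lies on uncountably many branches of $\tau'$. Each node therefore has two incomparable extensions, and lies on continuum many branches which use only countably many ordinals in total. One of these is outside $A$. If no node of $\tau'$ extending $x_\delta|n$ branched off $x_\delta$ to the left, or if none did to the right, then $x_\delta$ would be definable from $\tau'$ and $x_\delta|n$. This is impossible, because $\delta\notin N$. So $x_\delta$ splits $\tau$.

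Suppose now that we are in the situation of Lemma \ref{atom}. By (b) and (c), $x=x_\delta$ with $\delta=\delta_N$. Let $\BB\in N$ be a base of cardinality $\omega_1$, and put
$$Y(V,n)=\{\psi(z')(n):z'\in V\cap G\}\qquad(V\in\BB,\ n<\omega).$$
There is $c:\omega_1\To\omega$ in $N$ which is unbounded on each uncountable $Y(V,n)$, since there are at most $\omega_1$ such sets. Since $\bb>\omega_1$, some $g\in N\cap\omega^\omega$ eventually dominates all the functions $c\circ x_\alpha$. For some $n_0$, the point $z$ lies in the relatively closed set
$$C=\{z'\in G:c(\psi(z')(n))\le g(n)\text{ for all }n\ge n_0\}.$$
By Lemma \ref{generic} there is $V\in\BB\cap N$ with $z\in V\cap G\subset C$. Then $\bigcup_{n\ge n_0}Y(V,n)$ is countable and belongs to $N$, so it is bounded below $\delta$. But it contains $x_\delta(n)$ for all $n\ge n_0$, a contradiction.\END

In the rest of this section we assume that $\bb=\omega_1$. Let $\Omega=\omega+1$, and let $A=\{x_\alpha:\alpha<\omega_1\}\subset\omega^\omega$ be increasing and unbounded for the order $\le^*$ of eventual domination. We take it strictly increasing. Each element of $\omega^\omega$ dominates only countably many $x_\alpha$, so $A$ meets each compact subset of $\omega^\omega$ in a countable set. Let $\Delta(\alpha,\beta)$ be the first place where $x_\alpha$ and $x_\beta$ differ. Fix injections $d_\beta:\beta\To\omega$ such that $\{d_\beta|\gamma:\gamma\le\beta<\omega_1\}$ is countable for each $\gamma$, as in the usual construction of an Aronszajn tree. Put
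$$J_\beta=\{\alpha<\beta:d_\beta(\alpha)\le x_\beta(\Delta(\alpha,\beta))\}.$$
For each $n$, only finitely many $\alpha\in J_\beta$ have $\Delta(\alpha,\beta)=n$. So we can choose pairwise disjoint cylinders $V_{\beta\alpha}\ni x_\alpha$, $\alpha\in J_\beta$, of length greater than both $n$ and $x_\beta(n)$, where $n=\Delta(\alpha,\beta)$. We define $U_{x_\beta}$ by recursion. Inside $V_{\beta\alpha}$ it coincides with $U_{x_\alpha}$. Outside these cylinders it consists of the points lexicographically smaller than $x_\beta$.

The cylinders $V_{\beta\alpha}$ form a locally finite family in $B\setminus\{x_\beta\}$. By induction on $\beta$ we get a splitting, in which the second alternative is needed only at points $x_\alpha$ with $\alpha<\beta$. If $\alpha\in J_\beta$, then $e_{x_\beta}=e_{x_\alpha}$ on $\pi^{-1}(x_\alpha)$. The next lemma is due to Todor\v{c}evi\'c \cite{Tod1}, and we include the proof.

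\begin{lem}\label{key}
Given $k$-tuples $(\beta_i^\xi)_{i<k}$ of countable ordinals, $\xi<\omega_1$, there are $\eta<\xi$ such that $\beta^\eta_i\in J_{\beta_i^\xi}\cup\{\beta_i^\xi\}$ for all $i$.
\end{lem}

\PROOF After thinning out and discarding the constant coordinates, we may assume that $k>0$ and that each map $\xi\mapsto\beta_i^\xi$ is injective. Let $y^\xi=(x_{\beta_i^\xi})_{i<k}$. Choose a countable set $D\subset\omega_1$ such that $\{y^\eta:\eta\in D\}$ is dense in $\{y^\xi:\xi<\omega_1\}$, and choose $\gamma$ above all $\beta_i^\eta$ with $\eta\in D$. There is an uncountable set of $\xi>\sup D$ for which all $\beta_i^\xi$ exceed $\gamma$ and $d_{\beta_i^\xi}|\gamma=d^i$ does not depend on $\xi$.

For these $\xi$, the functions $\min_iy_i^\xi$ form an unbounded family, so their values at some place are unbounded. Hence some sequence $y^{\xi_n}$ converges in $B^k$ to a point $y$ such that each $y_i$ takes the value $\omega$. Let $m_i$ be the first place where $y_i$ does so. Choose $\eta\in D$ with $y_i^\eta|m_i=y_i|m_i$ for all $i$. For large $n$ we have $\Delta(\beta_i^\eta,\beta_i^{\xi_n})=m_i$ and $y_i^{\xi_n}(m_i)\ge d^i(\beta_i^\eta)$ for all $i$.\END

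\begin{lem}\label{nobio}
Let $z_\xi\in C(K)$ and $\mu_\xi\in B_{C(K)^*}$ for $\xi<\omega_1$, and let $\varepsilon>0$. Then there are $\eta<\xi$ with $|\mu_\eta(z_\xi)-\mu_\xi(z_\xi)|<\varepsilon$.
\end{lem}

\PROOF By thinning out, scaling and approximating, we may assume that the $z_\xi$ are locally constant and rational-valued, that $\|z_\xi\|\le1$, and that the numbers $\mu_\xi(z_\xi)$ differ by less than $\varepsilon/2$.

Fix $\xi$. The set $P$ of points $y\in B$ such that $z_\xi$ is not constant on $\pi^{-1}(y)$ is closed. It is a countable subset of $A$, because $z_\xi$ depends only on $\pi$ and finitely many $e_x$. By compactness, each $y\in P$ lies in a cylinder $[t_y]$ over which $z_\xi$ is a function of $e_y$. We take these cylinders so small that
$$\sum_{y\in P}|\mu_\xi|\bigl(\pi^{-1}([t_y]\setminus\{y\})\bigr)<\varepsilon/4.$$
Two cylinders are nested or disjoint. So $P$ is covered by finitely many pairwise disjoint ones among them, say $[t_i]$, $i<k$, corresponding to points $x_{\beta_i^\xi}$. Over the rest of $B$, $z_\xi$ is the composition of $\pi$ with a locally constant rational-valued function.

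There are only countably many possibilities for this function, for the $t_i$, and for the values of $z_\xi$ over $[t_i]$ where $e_{x_{\beta_i^\xi}}$ is $0$ and where it is $1$. So we may assume that none of these depends on $\xi$. Take $\eta<\xi$ as in Lemma \ref{key}. Then $z_\xi=z_\eta$ outside $\bigcup_i\pi^{-1}([t_i]\setminus\{x_{\beta_i^\eta}\})$, and therefore $|\mu_\eta(z_\xi-z_\eta)|<\varepsilon/2$.\END

\noindent PROOF OF THEOREM \ref{small} WHEN $\bb=\omega_1$: We first check $(\dagger)$. Let $\tau'\in N$ be the tree of all $s$ such that $s\subset x_\alpha\in[\tau]$ for uncountably many $\alpha$. All but countably many $x_\alpha\in[\tau]$ are branches of $\tau'$, and $x_\delta$ is one of them. By unboundedness, each node of $\tau'$ has an extension with infinitely many immediate successors. So each node lies on a Cantor set of branches, and hence on a branch outside $A$.

Define $h:\tau'\To\omega$ in $N$ as follows. If $s$ has finitely many immediate successors $s\cat l$, let $h(s)$ be the largest $l$. Otherwise choose a successor $s\cat l$ and a node $t\supseteq s\cat l$ with infinitely many immediate successors, and put $h(s)=\max(l,|t|)$. There are infinitely many $n$ with $x_\delta(n)>h(x_\delta|n)$, since otherwise $x_\delta$ would be dominated by an element of $N$.

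For such $n$, the node $s=x_\delta|n$ is of the second kind. The cylinders $V_{\delta\alpha}$ with $\Delta(\alpha,\delta)=n$ are finitely many, and longer than the chosen node $t$. So all but finitely many immediate successors of $t$ determine cylinders contained in $U_{x_\delta}$. All but finitely many immediate successors of $s$ determine cylinders disjoint from $U_{x_\delta}$. Thus $x_\delta$ splits $\tau$.

Suppose now that we are in the situation of Lemma \ref{atom}. Since $x\notin N$, we have $x_\xi\le^*x$ for all $\xi<\delta_N$. Choose a rational $r>0$ and an initial segment $s$ of $x$ such that $|\mu|(\pi^{-1}(x))>2r$ and $m_z([s]\setminus\{x\})\le r$.

Fix $\xi<\delta_N$, and $n$ such that $x(k)\ge x_\xi(k)$ for $k\ge n$. The open set
$$O=\{y\in[s]:y(k)<x_\xi(k)\text{ for some }k\ge n\}$$
belongs to $N$, and $m_z(O)\le r$. This is a closed condition on $z\in G_0$. By Lemma \ref{generic}, $m_{z'}(O)\le r$ for all $z'\in V\cap G_0$, where $V$ is some open ball containing $z$. By the monotonicity of $\partial\varphi$ and the separation theorem, $\partial\varphi(V)$ is contained in the weak$^*$ closed convex hull of $\Phi(V\cap G_0)$. Therefore $|\nu|(\pi^{-1}(O))\le r$ for all $\nu\in\partial\varphi(V)$, as this condition is convex and weak$^*$ closed.

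We have proved the following statement for each $\xi<\delta_N$, with witnesses $z,\mu,x$. By elementarity it holds for each $\xi<\omega_1$. There are $z_\xi\in C(K)$, $\mu_\xi\in\partial\varphi(z_\xi)$, $y_\xi\in[s]\cap\omega^\omega$ and $r_\xi>0$ such that:
\begin{enumerate}
\item[(i)] $|\mu_\xi|(\pi^{-1}(y_\xi))>2r$;
\item[(ii)] $|\nu|(\pi^{-1}(y))\le r$ whenever $\|z'-z_\xi\|\le r_\xi$, $\nu\in\partial\varphi(z')$, $y\in[s]\cap\omega^\omega$ and $x_\xi\not\le^*y$.
\end{enumerate}
Put $a_\xi=\mu_\xi(z_\xi)-\varphi(z_\xi)=\sup(\mu_\xi-\varphi)$. Pass to an uncountable set of indices on which $r_\xi\ge r'>0$, the $a_\xi$ differ by less than $\varepsilon=rr'/2$, and $x_\xi\not\le^*y_\eta$ for $\eta<\xi$. Lemma \ref{nobio} gives $\eta<\xi$ in this set such that
$$\mu_\eta(z_\xi)-\varphi(z_\xi)>a_\xi-\varepsilon>a_\eta-2\varepsilon.$$
So $\mu_\eta$ is a $2\varepsilon$-subgradient of $\varphi$ at $z_\xi$. By the Br\o ndsted-Rockafellar theorem \cite{Phelps}, there are $z'$ and $\nu\in\partial\varphi(z')$ with $\|z'-z_\xi\|\le2\varepsilon/r=r'$ and $\|\nu-\mu_\eta\|\le r$. By (i), $|\nu|(\pi^{-1}(y_\eta))>r$, which contradicts (ii).\END

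\section{The reflecting case}\label{reflection}

Put $\theta_j=\lambda_{j+2}^+$. For a model $M$ and $j<\delta_M$, let $M^{(j)}=M[\lambda_j]$. This is the union of the members of $M$ of cardinality at most $\lambda_j$.

\begin{defn}
Let $a$ be a countable set and $j\in\delta_a$. We say that $a$ is \emph{$j$-blind} if some element of $H_{\theta_j}$ belongs to $M^{(j)}$ for no model $M\sqsupseteq a\cap H_{\theta_j}$.
\end{defn}

If $a$ is $j$-blind and $a\sqsubseteq a'$, then $a'$ is $j$-blind. Our reflection principle is the following.
\begin{enumerate}
\item[(R)] There is $j<\omega_1$ such that every $p\in H_\chi$ belongs to a model $N\ni j$ which has no $j$-blind extension.
\end{enumerate}

\begin{prop}\label{Rcase}
If {\rm(R)} holds, then the splitting of Theorem \ref{small} has a resistant system of trees.
\end{prop}

Fix $j$ as in (R), and write $\kappa=\lambda_j$ and $\theta=\theta_j$. Let $T^*$ be the set of countable $c\subset\kappa$ such that $\delta_c$ is a nonzero limit ordinal. Let $\PP$ be the family of stationary subsets of $T^*$ which are upward closed in $(T^*,\sqsubseteq)$, ordered by inclusion. Then $|\PP|\le\lambda_{j+2}<\theta$.

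\begin{lem}\label{catch}
Let $N\ni j$ be a model which is not $j$-blind, and let $D\in N$ be dense in $\PP$. Then there are an extension $N'$ of $N$ and $T\in D\cap N'$ with $N'\cap\kappa\in T$.
\end{lem}

\PROOF Let $S$ be the set of countable $b\prec H_\theta$ for which there is no countable $b'\prec H_\theta$ such that $b\sqsubseteq b'$ and $b'\cap\kappa\in T$ for some $T\in D\cap b'$. We claim that $b=N\cap H_\theta$ is not in $S$.

Suppose that it is. Since $b\in H_\theta$ and $N$ is not $j$-blind, there are a model $M\sqsupseteq b$ and $Z\in M$ with $b\in Z$ and $|Z|\le\kappa$. As $D,j\in b$, we have $S\in M$. Let $h\in M$ map $\kappa$ onto $\bigcup(Z\cap S)$, and put
$$T_0=\{c\in T^*:\text{there is }b_0\in S\text{ with }b_0\subset h[c]\text{ and }\delta_{b_0}=\delta_c\}.$$
This set is upward closed, belongs to $M$ and contains $M\cap\kappa$. So $T_0\in\PP$. Take $T\in D$ with $T\subset T_0$, and a model $M'$ containing $T$, $h$ and $\theta$ with $M'\cap\kappa\in T$. Then some $b_0\in S$ satisfies $b_0\sqsubseteq M'\cap H_\theta$. This contradicts the definition of $S$, and proves the claim.

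So there are $b'\sqsupseteq b$ and $T$ as in the definition of $S$. Let $N'=N[(b'\cap\kappa)\cup\{T\}]$. Each countable ordinal in $N'$ has the form $F(u)$, where $u\in b'$ and $F\in N$ maps $(\kappa\cup\PP)^{<\omega}$ into $\omega_1$. Such an $F$ belongs to $N\cap H_\theta\subset b'$, so $F(u)<\delta_N$. Thus $N'\sqsupseteq N$, and $N'\cap\kappa\in T$ because $T$ is upward closed.\END

\noindent PROOF OF PROPOSITION \ref{Rcase}: For $T\in\PP$ and $s\in\Lambda^{<\omega}$, let $T_s=\{c\in T:s\subset x_{\delta_c}\}$. Let $\tau_T$ be the tree of those $s$ for which $T_s$ is stationary. Suppose that $N$ is a model containing $T$, $\kappa$ and the enumerated splitting, and that $N\cap\kappa\in T$. Then $x_{\delta_N}\in[\tau_T]$, and by $(\dagger)$ the point $x_{\delta_N}$ splits $\tau_T$. Such models exist for each $T$, so $\tau_T$ has a branch outside $A$. If $s\in\tau_T$, then $T_s\in\PP$ and all nodes of $\tau_{T_s}$ are comparable with $s$. Clearly $\PP$ has no minimal elements, so we have a system of trees.

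Let $\sigma$ be a strategy of II. By (R), there is a model $N_0$ containing $j$, $\sigma$ and the enumerated splitting, which has no $j$-blind extension. We build extensions $N_0\sqsubseteq N_1\sqsubseteq\cdots$ and a play following $\sigma$. Its first $n$ rounds will belong to $N_n$, and their last move $T_n$ will contain $N_n\cap\kappa$. We start with $T_0=T^*$.

Let $D\in N_n$ consist of the answers of $\sigma$ to the possible next moves of I, together with all $T\in\PP$ for which $T\cap T_n$ is nonstationary. This set is dense. Lemma \ref{catch} gives $N_{n+1}$ and $T_{n+1}\in D\cap N_{n+1}$. The set $T_n\cap T_{n+1}$ contains $N_{n+1}\cap\kappa$, so it is stationary. Hence $T_{n+1}$ is the answer of $\sigma$ to a move of I, which we choose in $N_{n+1}$.

Finally, let $N=\bigcup_nN_n$. Each move $T$ of the play belongs to $N$ and contains $N\cap\kappa$. So $x_{\delta_N}$ splits $\tau_T$.\END

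\section{A split compactum of singular weight}\label{high}

Let $H=H_\lambda$. This set has cardinality $\lambda$ and contains its countable subsets as elements. A \emph{slalom} is a function $f$ on $\omega_1$ such that $f(j)\subset\lambda$ and $|f(j)|\le\lambda_j$ for all $j$. A pair $(a,w)$ is \emph{admissible} if:
\begin{itemize}
\item $a$ is a countable subset of $H$, $\delta_a$ is a nonzero limit ordinal, and $w:\delta_a\To\lambda$;
\item for each $j<\delta_a$ there is $Z\in a$ with $w(j)\in Z\subset\lambda$ and $|Z|\le\lambda_j$.
\end{itemize}
We say that $f$ \emph{captures} $w$ if $w(j)\in f(j)$ for cofinally many $j<\delta_a$. The following proposition will be proved in section \ref{nonreflection}.

\begin{prop}\label{family}
If {\rm(R)} fails, then there is a family $\WW$ of admissible pairs such that:
\begin{enumerate}
\item[(W1)] The set of first coordinates of members of $\WW$ is stationary in $[H]^\omega$.
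\item[(W2)] For each slalom $f$, the set of $c\in[H]^\omega$ for which there is $(a,w)\in\WW$ with $a\sqsubseteq c$ and $w$ captured by $f$ is nonstationary.
\end{enumerate}
\end{prop}

Fix such a family. Our \emph{letters} are the countable ordinals and the triples $(j,Z,u)\in H$ such that $j<\omega_1$, $Z\subset\lambda$, $|Z|\le\lambda_j$ and $u$ is a countable subset of $H$. Let $\Lambda$ be the discrete set of letters and $\Omega$ its one-point compactification. Let $A$ be the set of all $x\in\Lambda^\omega$ for which there is $(a,w)\in\WW$ such that:
\begin{itemize}
\item the ordinals occurring as letters of $x$ are less than $\delta_a$;
\item each triple $(j,Z,u)$ occurring in $x$ satisfies $j<\delta_a$ and $w(j)\in Z$;
\item in these triples, the ordinals $j$ are cofinal in $\delta_a$ and the sets $u$ cover $a$.
\end{itemize}
The ordinal $\delta(x)=\delta_a$ is determined by $x$, and it is not a letter of $x$. Put
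$$U_x=\bigcup_{n<\omega}[(x|n)\cat\delta(x)].$$
Then $1_{U_x}$ is locally constant off $x$, so we have a splitting. As $\lambda^\omega=\lambda$, the space $K$ has weight $\lambda$.

\begin{prop}\label{bigWA}
For this splitting, $C(K)$ is weak Asplund.
\end{prop}

\PROOF Suppose that we are in the situation of Lemma \ref{atom}, with $\WW\in N$. Let $(a,w)$ witness that $x\in A$, and let $\delta=\delta(x)$. By (c), the letters of $x$ belong to $N$, so $a\subset N$ and $\delta\le\delta_N$.

Let $Q$ be the set of finite sequences of letters in which $\delta$ occurs exactly once, at the end. Their cylinders are pairwise disjoint. Consider the map $q$ on $K$ whose coordinates are the functions $1_{[s]}\circ\pi$ for $s\in Q$, and the functions $e_{x'}$ for $\delta(x')=\delta$. The value $q(\hat y)$ is constant for $y$ in each $[s]$, $s\in Q$, and it is $0$ for the other $y$. So the points of $q(K)$ at which a coordinate of the first kind equals $1$ are isolated. At any other point, at most one coordinate equals $1$, because two different sets $U_{x'}$ share only finitely many of these cylinders. Hence $q(K)$ is scattered. Since $q$ separates the points over $x$, (b) implies that $\delta\notin N$. Therefore $\delta=\delta_N$ and $a\sqsubseteq N\cap H$.

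Take in $N$ a base $\BB$ written as an increasing union $\bigcup_{i<\omega_1}\BB_i$ with $|\BB_i|\le\lambda_i$. For $i<\omega_1$ and $V\in\BB_i$, choose a triple $l(V,i)=(j,Z,u)$ with $j\ge i$ which occurs in $\psi(z')$ for some $z'\in V\cap G$, if there is such a triple. We make these choices by a function in $N$. Let $f(j)$ be the union of the sets $Z$ in all the chosen triples with first term $j$. Then $f$ is a slalom and $f\in N$.

By (W2), $f$ does not capture $w$. So for some $i_0<\delta$, the point $z$ lies in the set
$$C=\{z'\in G:\text{no triple }(j,Z,u)\text{ in }\psi(z')\text{ has }j\ge i_0\text{ and }Z\subset f(j)\}.$$
This set is relatively closed in $G$ and belongs to $N$. Lemma \ref{generic} gives $V\in\BB\cap N$ with $z\in V\cap G\subset C$. Take $i<\delta$ with $i\ge i_0$ and $V\in\BB_i$. Since $\psi(z)=x$ contains a triple with first term at least $i$, the triple $l(V,i)$ is defined. It shows that some point of $V\cap G$ is not in $C$, a contradiction.\END

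\begin{prop}\label{bigres}
This splitting has a resistant system of trees.
\end{prop}

\PROOF Order the triples with a given first term by inclusion in the other two terms. Call $Y\subset\Lambda$ \emph{large} if it contains all countable ordinals and, for all sufficiently large $j<\omega_1$, it contains all triples above some triple with first term $j$. The large sets form a filter. Call $Y$ \emph{positive} if its complement is not large.

Let $\PP$ be the set of trees $p$ having a node, the \emph{stem}, which is comparable with all nodes, and such that $\{l:t\cat l\in p\}$ is large for each $t\in p$ extending the stem. Order $\PP$ by inclusion and put $\tau_p=p$. Eventually constant sequences are not in $A$, so this is a system of trees.

If $x\in A\cap[p]$, then $x$ splits $p$. Indeed, for large $n$, extend $(x|n)\cat\delta(x)$ and $(x|n)\cat(\delta(x)+1)$ by zeros. This gives two branches of $p$ outside $A$, the first in $U_x$ and the second not. So it is enough to find, for a given strategy $\sigma$ of II, a play whose stems converge to a point of $A$.

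By (W1) there are a model $N\ni\sigma$ and a function $w$ such that $(a,w)\in\WW$, where $a=N\cap H$. Let $\delta=\delta_N$. Call a letter \emph{good} if it belongs to $N$ and is either an ordinal or a triple $(j,Z,u)$ with $w(j)\in Z$. Admissibility and elementarity give two facts.
\begin{enumerate}
\item Each large $Y\in N$ contains a good triple $(j,Z,u)$ with $j$ above any given ordinal less than $\delta$, and with $u$ containing any given element of $a$.
\item Each positive $Y\in N$ contains a good letter. Indeed, either $Y$ contains an ordinal, or for some $j<\delta$ it is cofinal among the triples with first term $j$.
\end{enumerate}

Suppose that a finite play following $\sigma$ belongs to $N$ and ends with a move $p$ of II whose stem $s$ consists of good letters. At the start we take $p=\Lambda^{<\omega}$. Let $R$ be the set of stems of the answers of $\sigma$ to the possible next moves of I. We define a rank on the nodes $t\in p$ extending $s$. The nodes in $R$ have rank $0$. A node $t$ has rank at most $\alpha>0$ if it is in $R$, or if $t\cat l$ has rank less than $\alpha$ for a positive set of letters $l$.

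Every such node has a rank. For if $t$ has none, then $t\cat l$ is a node of $p$ without rank for a large set of $l$. Repeating this, we get $q\le p$ with stem $t$ in which no node extending $t$ has a rank. But the stem of the answer of $\sigma$ to $q$ is such a node, and it is in $R$.

The rank function belongs to $N$. Extend $s$ in $p$ by a good triple as in (1). Then use (2) finitely many times to add good letters which decrease the rank, until a node $t\in R\cap N$ is reached. Choose in $N$ a move of I to which $\sigma$ answers with a tree with stem $t$. This completes a round. By bookkeeping in the uses of (1), the union of all the stems is a point of $A$, with witness $(a,w)$.\END

\section{The non-reflecting case}\label{nonreflection}

We assume that (R) fails, and prove Proposition \ref{family}. For each $j$ there is $p_j\in H_\chi$ such that every model containing $j$ and $p_j$ has a $j$-blind extension. Unions of increasing sequences of extensions are extensions. So we have:
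\begin{enumerate}
\item[$(*)$] Every model $N$ containing $(p_j)_{j<\omega_1}$ has an extension which is $j$-blind for all $j<\delta_N$.
\end{enumerate}

To prove (W1), we must find for each $F:H^{<\omega}\To H$ a pair $(a,w)\in\WW$ with $a$ closed under $F$. To prove (W2), it is enough to find a parameter such that no model $N$ containing it satisfies $a\sqsubseteq N$ for a pair $(a,w)\in\WW$ with $w$ captured by $f$.

For a nonzero limit $\delta<\omega_1$, the cardinal $\lambda_\delta$ is a strong limit of countable cofinality. Let $\Sigma$ be the set of those $\delta$ for which $2^{\lambda_\delta}>\lambda_\delta^+$. We distinguish two cases.

\medskip
\noindent PROOF OF PROPOSITION \ref{family} WHEN $\Sigma$ IS NONSTATIONARY: Let $C$ be a club of nonzero limit ordinals disjoint from $\Sigma$, and fix $\delta\in C$. Enumerate as $F_\xi$, $\xi<\lambda_\delta^+$, all partial functions from $H_{\lambda_\delta}^{<\omega}$ to $H_{\lambda_\delta}$. Enumerate as $f_\xi$, $\xi<\lambda_\delta^+$, all functions on $\delta$ with $f_\xi(j)\subset\lambda_{j+1}$ and $|f_\xi(j)|\le\lambda_j$.

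Each ordinal less than $\lambda_\delta^+$ is an increasing union of sets $I_j$, $j<\delta$, with $|I_j|\le\lambda_j$. So we can choose $w_\xi\in\prod_{j<\delta}\lambda_{j+1}$ such that, for each $\zeta\le\xi$, we have $w_\xi(j)\notin f_\zeta(j)$ for all sufficiently large $j<\delta$.

Look for a set $a$ such that $\delta_a=\delta$, the pair $(a,w_\xi)$ is admissible, $F_\xi$ is defined on $a^{<\omega}$ and maps it into $a$, and $a$ is $j$-blind for all $j<\delta$. If there is one, choose one, call it $a^{\delta,\xi}$, and put $(a^{\delta,\xi},w_\xi)$ in $\WW$.

(W1) Suppose that no first coordinate of a member of $\WW$ is closed under $F$. For $\delta\in C$, let $\xi(\delta)$ be the index of $F\cap H_{\lambda_\delta}$, and let $w^\delta$ be the corresponding $w_{\xi(\delta)}$. Then $a^{\delta,\xi(\delta)}$ does not exist. Put $g(j)=\{w^\delta(j):j<\delta\in C\}$. By $(*)$, there is a model $N$ containing $F$, $C$ and $g$ which is $j$-blind for all $j<\delta_N$. Then $\delta=\delta_N\in C$, and $a=N\cap H$ is contained in $H_{\lambda_\delta}$ and closed under $F$. The sets $g(j)$ show that $(a,w^\delta)$ is admissible. So $a^{\delta,\xi(\delta)}$ exists, a contradiction.

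(W2) Let $f$ be a slalom. For $\delta\in C$, let $\zeta(\delta)$ be the index of $(f(j)\cap\lambda_{j+1})_{j<\delta}$. If $f$ captures the function $w_\xi$ chosen at $\delta$, then $\xi<\zeta(\delta)$. Write $\zeta(\delta)=\bigcup_{j<\delta}I_j^\delta$ with $|I_j^\delta|\le\lambda_j$. For each $\delta\in C$ above $j$ and each $\xi\in I_j^\delta$ such that $a^{\delta,\xi}$ exists, choose an element which witnesses that $a^{\delta,\xi}$ is $j$-blind. Let $Z_j$ be the set of these elements, so that $|Z_j|\le\lambda_j$.

If a model $N$ contains $(Z_j)_{j<\omega_1}$, then $Z_j\subset N^{(j)}$ for all $j<\delta_N$. Hence $a^{\delta,\xi}\sqsubseteq N$ is impossible when $\xi<\zeta(\delta)$.\END

For the other case, fix for each limit ordinal $\alpha<\lambda$ a strictly increasing cofinal map $c_\alpha:\operatorname{cf}\alpha\To\alpha$. Call a countable set $b\subset H_{\theta_1}$ \emph{narrow} if $\delta_b$ is a nonzero limit ordinal and there are a regular cardinal $\kappa_b\in(\lambda_0,\lambda_3]$ and an ordinal $\varepsilon_b<\kappa_b$ such that
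\begin{equation}\label{narrow}
\kappa_b\in M^{(0)}\quad\text{and}\quad M^{(0)}\cap\kappa_b\subset\varepsilon_b\quad\text{for every model }M\sqsupseteq b.
\end{equation}
We fix $\kappa_b$ and $\varepsilon_b$ for each narrow $b$. There are at most $\lambda_4$ narrow sets.

\begin{lem}\label{narrowlem}
Every model containing $p_0$ has an extension $N'$ such that $N'\cap H_{\theta_1}$ is narrow.
\end{lem}

\PROOF Start with a $0$-blind extension $N$. The set $N\cap H_{\theta_1}$ contains a bijection between $\lambda_3$ and $H_{\theta_0}$. So there is $\eta<\lambda_3$ such that $\eta\notin M^{(0)}$ for all models $M\sqsupseteq N\cap H_{\theta_1}$. Among these models, choose $M$ for which $\gamma=\min\{\alpha\in M^{(0)}:\alpha>\eta\}\le\lambda_3$ is least.

Let $Y$ be the family of subsets of $\lambda_3+1$ of cardinality at most $\lambda_0$, and take $Z\in Y\cap M$ with $\gamma\in Z$. Since $|Y|=\lambda_3$, all functions $Y\To\omega_1$ in $N$ belong to $N\cap H_{\theta_1}\subset M$. So $N'=N[\{Z\}]$ is an extension of $N$.

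Let $b=N'\cap H_{\theta_1}$. For every model $M\sqsupseteq b$, the set $M^{(0)}$ contains $\gamma$ and, by minimality, misses $[\eta,\gamma)$. As $\lambda_0\subset M^{(0)}$, the ordinal $\gamma$ is a limit of cofinality $\kappa>\lambda_0$. The set $b$ contains a sequence $(c'_\alpha)$ of increasing cofinal maps for the limit ordinals $\alpha\le\lambda_3$. Then \eqref{narrow} holds for $\kappa$ and any $\varepsilon<\kappa$ with $c'_\gamma(\varepsilon)\ge\eta$.\END

\noindent PROOF OF PROPOSITION \ref{family} WHEN $\Sigma$ IS STATIONARY: We use Shelah's theorem on the existence of scales \cite[Chapter II]{Shelah}. For each $\delta\in\Sigma$, it gives regular cardinals $\lambda_4<\rho_0<\rho_1<\cdots$ with supremum $\lambda_\delta$, and a sequence $(g_\beta)_{\beta<\lambda_\delta^+}$ in $\prod_k\rho_k$ which is increasing and cofinal for eventual domination. We omit $\delta$ from the notation when it is clear.

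Write each $\gamma<\lambda_\delta^+$ as $\bigcup_nI(\gamma,n)$ with $|I(\gamma,n)|\le\rho_n$. Let $Y(\gamma,n)$ be the closure in the ordinals of $\{g_\beta(k):\beta\in I(\gamma,n),\ k<\omega\}$. Call $y\in\prod_k\rho_k$ \emph{exceptional} if there are no $\gamma,n$ such that $y(k)\in Y(\gamma,n)$ for all large $k$. Since $\lambda_\delta$ is a strong limit, at most $\lambda_\delta^+$ sequences are not exceptional.

Let $\WW$ consist of the admissible pairs $(a,w)$ with $\delta=\delta_a\in\Sigma$ for which there are a narrow $b\sqsubseteq a$, an exceptional $y$ and $\beta<\lambda_\delta^+$ such that:
\begin{enumerate}
\item[(i)] for each $k$, $\operatorname{cf}y(k)=\kappa_b$, and $y(k)=t_k(\delta,\kappa_b)$ for some function $t_k\in a$;
\item[(ii)] $c_{y(k)}(\varepsilon_b)\le g_\beta(k)<y(k)$ for all large $k$;
\item[(iii)] for each $j<\delta$, $w(j)=y(k)$, where $k$ is least with $\rho_k>\lambda_j$.
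\end{enumerate}

(W2) Let $N$ be a model containing the slalom $f$, the sequence $(c_\alpha)$, and the function assigning to each $\delta\in\Sigma$ the objects $\rho_k$, $g_\beta$ and $I(\gamma,n)$. Suppose that $(a,w)\in\WW$, that $a\sqsubseteq N$ and that $f$ captures $w$. The elementary submodel $N^{(0)}$ contains $\delta$ and $\kappa_b$, and hence each $y(k)$. By \eqref{narrow} and (ii),
\begin{equation}\label{gap}
N^{(0)}\cap[g_\beta(k),y(k))=\emptyset\quad\text{for all large }k.
\end{equation}
Define $h\in N^{(0)}\cap\prod_k\rho_k$ by
$$h(k)=\sup\Bigl(\rho_k\cap\bigcup\{f(j):\lambda_j<\rho_k\}\Bigr).$$
Some $g_\gamma$ with $\gamma\in N^{(0)}$ eventually dominates $h$. Since $f$ captures $w$, we have $g_\beta(k)<y(k)\le h(k)$ for infinitely many $k$. Hence $\beta<\gamma$, say $\beta\in I(\gamma,n)$. For large $k$, the ordinal $\sup(Y(\gamma,n)\cap y(k))$ belongs to $N^{(0)}$ and is at least $g_\beta(k)$. By \eqref{gap} it equals $y(k)$. So $y(k)\in Y(\gamma,n)$ for all large $k$, although $y$ is exceptional.

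(W1) Fix $F$. We may assume that every countable set closed under $F$ has the form $N\cap H$ for a model $N$. For each narrow $b$ with $\delta=\delta_b\in\Sigma$, consider the following game. In round $k$:
\begin{itemize}
\item II plays $\zeta_k<\rho_k$;
\item I plays $\xi_k<\rho_k$;
\item II plays an ordinal $y(k)\in(\xi_k,\rho_k)$ of cofinality $\kappa_b$ with $c_{y(k)}(\varepsilon_b)\le\zeta_k$, and a function $t_k\in H$ with $t_k(\delta,\kappa_b)=y(k)$.
\end{itemize}
Player II wins if he can always move and the closure $a$ of $b\cup\{t_k:k<\omega\}$ under $F$ satisfies $\delta_a=\delta$. If II loses, he does so at a finite stage. So the game is determined, by the Gale-Stewart theorem.

We claim that II has a winning strategy for some $b$. Otherwise, fix a winning strategy $\sigma_b$ of I for every $b$. By recursion on $k$, we define ordinals $y_k^{\delta,\kappa}<\rho_k^\delta$ of cofinality $\kappa$, for all $\delta\in\Sigma$ and all regular $\kappa\in(\lambda_0,\lambda_3]$. At the same time we define round $k$ of a play against each $\sigma_b$.

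Given the earlier rounds, the answer of $\sigma_b$ to $\zeta_k$ defines a function $\rho_k^{\delta_b}\To\rho_k^{\delta_b}$. Since $\rho_k^\delta$ is regular and larger than $\lambda_4$, we can choose $y_k^{\delta,\kappa}$ closed under these functions for all $b$ with $\delta_b=\delta$. In the game for $b$, with $\delta=\delta_b$, player II uses $y(k)=y_k^{\delta,\kappa_b}$ and $\zeta_k=c_{y(k)}(\varepsilon_b)$. As $t_k$ he uses the restriction of the function $(\delta',\kappa')\mapsto y_k^{\delta',\kappa'}$ to the pairs where its value is less than $\lambda_j$. Here $j<\delta$ is least with $\rho_k^\delta\le\lambda_j$. These moves are legal.

By Lemma \ref{narrowlem} and the stationarity of $\Sigma$, there is a model $N$ containing $F$ and the array $(y_k^{\delta,\kappa})$ such that $\delta_N\in\Sigma$ and $b=N\cap H_{\theta_1}$ is narrow. The functions $t_k$ played in the game for $b$ belong to $N$. So II wins this play against $\sigma_b$, and the claim is proved.

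Fix such a $b$ and a winning strategy of II. The move $\zeta_k$ depends only on $\xi_0,\dots,\xi_{k-1}$, so it has fewer than $\rho_k$ possible values. Hence there is $\beta$ such that, for all large $k$, we have $\zeta_k\le g_\beta(k)$ in every play. Let I play only ordinals $\xi_k\ge g_\beta(k)$. In each position he can still obtain $\rho_k$ different answers $y(k)$. So the number of resulting sequences $y$ is $\prod_k\rho_k=2^{\lambda_\delta}>\lambda_\delta^+$, and one of them is exceptional.

Take the corresponding closure $a$, and define $w$ by (iii). Then $b\sqsubseteq a$, and (i) and (ii) hold. We have $a=N\cap H$ for a model $N$, and $y(k)\in N^{(0)}$ by (i) and \eqref{narrow}. So $y(k)$ lies in a member of $N$ of cardinality at most $\lambda_0$. Intersecting it with some $\lambda_i>y(k)$, $i<\delta$, we get such a set in $a$. Thus $(a,w)$ is admissible, and it belongs to $\WW$.\END

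\noindent PROOF OF THEOREM \ref{main}: If (R) holds, take the splitting of Theorem \ref{small} and apply Proposition \ref{Rcase}. If (R) fails, take the splitting of section \ref{high}, which exists by Proposition \ref{family}, and apply Propositions \ref{bigWA} and \ref{bigres}. In both cases $K$ is zero-dimensional, its weight is at most $\beth_{\omega_1}$, $C(K)$ is weak Asplund, and there is a resistant system of trees. Proposition \ref{product} provides the set $\Gamma$.\END

\end{document}
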